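\documentclass[10pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rema}[thm]{Remark}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{ass}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand\Hom{\mathrm{Hom}}
\newcommand\End{\mathrm{End}}
\newcommand\Aut{\mathrm{Aut}}
\newcommand\Pic{\mathrm{Pic}}
\newcommand\MF{\mathrm{MF}}
\newcommand\Sg{\mathrm{Sg}}
\newcommand\Gr{\mathrm{Gr}}
\newcommand\Ku{\mathrm{Ku}}
\newcommand\Lin{\mathrm{Lin}}
\newcommand\Ind{\mathrm{Ind}}
\newcommand\Res{\mathrm{Res}}
\newcommand\id{\mathrm{id}}
\newcommand\m{\mathfrak{m}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}

\begin{document}

\begin{center} \LARGE
The center of a Landau--Ginzburg model\\ and equivalences of singularity categories
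\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip 3em

\begin{abstract}
In rational conformal field theory, invertible defects correspond to isomorphisms of centers, that is, of algebras of bulk fields. We find the corresponding statement for Landau--Ginzburg models, whose boundary conditions are the matrix factorizations of an isolated singularity.

We show that a defect is invertible if and only if its cospan of centers is invertible, and that up to shift it is then the graph of a change of coordinates. Picard groups of Landau--Ginzburg models are therefore finite and can be read off from the bulk. The same method shows that every dg equivalence between the singularity categories of two isolated hypersurface singularities of equal dimension comes, up to shift, from an isomorphism of the singularities. This holds in every characteristic, except that double points in characteristic two are not covered.

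As an application, we determine all Fourier--Mukai equivalences between Kuznetsov components of smooth Fano hypersurfaces of degree $d\ge3$ in $\PP^{n-1}$, for $d$ prime to $n$, in characteristic zero.
\end{abstract}

\tableofcontents

\section{Introduction}

The {\em center} of a category of boundary conditions is the algebra of bulk fields of a two-dimensional field theory. Davydov, Kong and Runkel \cite{dkr} made this construction functorial. A defect $P$ between two theories $\mathcal M$ and $\mathcal N$ is sent to a cospan
\begin{equation}\label{eq:intro-cospan}
 Z(\mathcal M)\longrightarrow Z(P)\longleftarrow Z(\mathcal N)\ ,
\end{equation}
where $Z(P)$ is the algebra of fields on the defect. The cospan is invertible precisely when both arrows are isomorphisms \cite[Sect.\,6.1]{dkr}. For rational theories the bulk determines the boundary \cite{kr}, and invertible defects correspond to isomorphisms of centers \cite{dkr-inv}. This duality has been extended to varying fusion categories \cite{kyz}. For finite tensor categories, indecomposable exact module categories are now known to correspond to Lagrangian algebras \cite{sy}. All these results concern abelian categories with finitely many simple objects.

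\medskip
In this paper we study the same question for Landau--Ginzburg models. Here a theory is a power series $W$ with an isolated critical point, its boundary conditions form a dg category of matrix factorizations, and its center is the Jacobian algebra $Z(W)=k[[x]]/J_W$, where $J_W=(\partial_1W,\dots,\partial_nW)$. The center alone has far too many automorphisms for the rational statement to carry over. We prove the following, first for power series of order at least three over an algebraically closed field $k$ of any characteristic.
\begin{itemize}
\item A defect is invertible if and only if its cospan is, and it is then the graph of a change of coordinates or the shift of such a graph (Theorem~\ref{thm:invertible}).
\item Up to shift, invertible defects from $W$ to $V$ are in bijection with those isomorphisms $Z(W)\to Z(V)$ which carry $W$ to $V$ modulo $J_V^2$. The Picard group of $W$ is finite (Theorem~\ref{thm:bulk}).
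\item Every $k$-linear dg equivalence between the singularity categories of $k[[x]]/(W)$ and $k[[y]]/(V)$ is induced, up to shift, by an isomorphism of these rings (Theorem~\ref{thm:sing}).
\end{itemize}
If $\mathrm{char}\,k\neq2$, the first and third statements also hold for double points, provided $W$ and $V$ have the same number of variables.

\subsection{The example of one variable}

Let $\mathrm{char}\,k=0$ and $W=x^d$ with $d\geq 3$. A defect from $W$ to itself is a matrix factorization of $y^d-x^d$. Each $d$-th root of unity $\zeta$ gives an invertible defect, namely the factorization of $y^d-x^d$ into $x-\zeta y$ and the complementary factor. Exchanging the two factors gives its shift.

The center is $k[x]/(x^{d-1})$, and its automorphism group has dimension $d-2$. An automorphism $x\mapsto\varphi(x)$ determines $\varphi(x)^d$ modulo $J_W^2=(x^{2d-2})$. The condition $\varphi(x)^d\equiv x^d$ modulo this ideal leaves only the maps $x\mapsto\zeta x$. Theorem~\ref{thm:bulk} thus says that the $2d$ defects above are all the invertible ones.

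\subsection{Singularity categories and projective hypersurfaces}

Bondal and Orlov \cite{bo} proved that a smooth projective variety with ample or anti-ample canonical bundle is determined by its derived category, and that all autoequivalences of this category are the evident ones. For isolated hypersurface singularities over $\mathbb C$, the analogue of the first statement is due to Hua and Keller \cite{hk}. Kalck \cite{kalck} extended it to singularities of different dimensions. The proof in \cite{hk} identifies the center with the Tyurina algebra and then applies the Mather--Yau theorem \cite{my}. It does not say that the given equivalence is induced by an isomorphism. It also does not apply in characteristic $p$, where already $x^p$ and $x^{p+1}$ have the same Tyurina algebra. Theorem~\ref{thm:sing} gives the analogue of both statements of Bondal and Orlov, including positive characteristic. We are not aware of an earlier determination of the equivalences in this generality, even over $\mathbb C$.

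For a smooth hypersurface $X\subset\PP^{n-1}$ of degree $d\le n$, graded matrix factorizations form the Kuznetsov component $\Ku(X)$ of the derived category of $X$ \cite{orlov}. Categorical Torelli theorems recover $X$ from $\Ku(X)$, with or without its degree shift functor \cite{hr,pi,lrz}. The equivalences themselves have been described for special classes, such as cubic threefolds, by means of stability conditions \cite{flz}. In Theorem~\ref{thm:graded} we determine all dg equivalences which commute with the degree shift. If $d\geq3$ is prime to $n$, every dg equivalence does so, and we obtain
$$
 \Aut\,\Ku(X)\ \cong\ \Lin(X)\times \ZZ^2/\ZZ(d,-2)\ ,
$$
where $\Lin(X)\subset \mathrm{PGL}_n$ is the stabilizer of $X$.

Throughout, equivalences are dg equivalences. We make no claim about exact equivalences of the underlying triangulated categories.

\subsection{Relation to two-dimensional field theory}

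Matrix factorizations of $V(y)-W(x)$ describe defects between B-twisted Landau--Ginzburg models \cite{br}. They are the 1-morphisms of a bicategory \cite{cr,cm}. In this language, Theorem~\ref{thm:invertible} says that every invertible defect of such a model is a symmetry of its Lagrangian, up to shift.

The proof also has a field-theoretic reading. Suppose that every even field on a defect is the image of a bulk field from the $y$-side. Then any bulk perturbation on the $x$-side can be compensated by one on the $y$-side, and the defect survives. We perturb by $\sum t_ix_i$ and regard the couplings $t_i$ as new fields. The pairs $(x_i,t_i)$ are now massive and can be integrated out by Kn\"orrer periodicity \cite{kn}. This expresses $x$ as a function of $y$ and exhibits the defect as a factorization supported on a graph.

Deforming a kernel together with its source and target is a standard technique, see \cite{toda}, and \cite{hw} for the obstruction theory of factorizations. The description of functors by factorizations is due to Dyckerhoff \cite{dy}, and in the graded case we use \cite{bfk}. The class of $W$ modulo $J_W^2$ is Joyce's d-critical structure \cite{joyce}.

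\bigskip
Section~\ref{sec:mf} collects facts about factorizations. Section~\ref{sec:center} introduces the cospan of a defect and contains the deformation argument. Invertible defects are classified in Section~\ref{sec:auto}. Sections~\ref{sec:sing} and~\ref{sec:graded} treat singularity categories and projective hypersurfaces. Two classical lemmas are proved in the appendix, in the generality we need.

\section{Matrix factorizations}\label{sec:mf}

In this section we fix notation and recall standard facts. The field $k$ is algebraically closed. We write $\m$ for the maximal ideal of the power series ring over $k$ under discussion.

\subsection{Factorizations and Koszul resolutions}

Let $A$ be a power series ring in finitely many variables over $k$ or over $k[\lambda^{\pm1}]$, and let $f\in A$. A {\em factorization} of $f$ is a finitely generated $\ZZ/2$-graded $A$-module $P$ with an odd endomorphism $D$ such that $D^2=f$. It is {\em free} if the module is free. Its {\em rank} is then the sum of the even and odd ranks. For two factorizations of $f$, the module $\Hom_A(P,Q)$ is a $\ZZ/2$-graded complex. We denote the homotopy category of free factorizations by $\MF(A,f)$, and the shift by $[1]$. Potentials add under tensor product. We use the following facts.

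\begin{itemize}
\item[(F1)] The category $\MF(A,f)$ is equivalent to the absolute derived category of all factorizations \cite{ep}. Thus every factorization defines an object of $\MF(A,f)$, and short exact sequences give triangles. Morphisms from a free $P$ to any $Q$ are computed by the complex $\Hom_A(P,Q)$.

\item[(F2)] For sequences $u,v$ in $A$, the {\em Koszul factorization} $K(u;v)$ of $\sum u_iv_i$ is $A\otimes\Lambda(\theta_1,\dots,\theta_n)$ with $D=\sum(u_i\,\partial/\partial\theta_i+v_i\theta_i)$. If $u$ is a regular sequence and $N$ is free, the projection $N\otimes K(u;v)\to N/(u)N$ is an isomorphism in the sense of (F1).

\item[(F3)] If $A$ is a power series ring over $k$ and $f\in\m$, then $\MF(A,f)$ is idempotent complete. Every object is isomorphic to a {\em minimal} one, that is, a free one with $D\equiv0$ modulo $\m$.

\item[(F4)] Multiplication by $f$, or by any partial derivative of $f$, is null-homotopic on a free factorization $P$. For the derivatives, differentiate $D^2=f$. If $a$ is null-homotopic on $P$, then the cone $P\otimes K(a;0)$ is isomorphic to $P\oplus P[1]$. Hence, if $a_1,\dots,a_l$ are null-homotopic on $P$, then $P$ is a direct summand of $P\otimes K(a_1,\dots,a_l;0)$.
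\end{itemize}

Let $T=k[[y]]$ and $A=T[[x_1,\dots,x_n]]$. Let $\pi:A\to T$ be a homomorphism of $T$-algebras, so that $\pi(x_i)=\psi_i\in\m$. A factorization $M$ of $\pi(f)$ over $T$ becomes a factorization $\pi_*M$ of $f$ over $A$.

\begin{lemma}\label{lem:end}
If $M$ is free over $T$, then the endomorphisms of $\pi_*M$ in $\MF(A,f)$ are computed by the complex
$$
 \End_T(M)\otimes_T K\big(\pi(\partial_{x_1}f),\dots,\pi(\partial_{x_n}f);0\big)\ ,
$$
and the identity corresponds to $\id_M\otimes1$.
\end{lemma}

\begin{proof}
Write $f-\pi(f)=\sum(x_i-\psi_i)v_i$, so that $\pi(v_i)=\pi(\partial_{x_i}f)$. By (F2), $\pi_*M\cong M\otimes_TK(x-\psi;v)$. By (F1), we may use the complex $\Hom_A(M\otimes_TK(x-\psi;v),\pi_*M)$, which is the stated one.
\end{proof}

\subsection{Periodicity and splitting}

The first lemma is Kn\"orrer periodicity \cite{kn} and the second is a form of the Morse lemma with parameters. We need them in all characteristics and allow $F=0$, so proofs are given in Appendix~\ref{app}.

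\begin{lemma}\label{lem:knorrer}
Let $T=k[[y]]$ and $F\in\m$, and let $u_1,\dots,u_n,v_1,\dots,v_n$ be new variables. The functor $M\mapsto M\otimes_TK(u;v)$ is a $T$-linear equivalence
$$\MF(T,F)\longrightarrow\MF\big(T[[u,v]],\,F+\textstyle\sum u_iv_i\big)\ .$$
\end{lemma}

\begin{lemma}\label{lem:split}
Let $\Phi\in\m^2\subset k[[x,t,y]]$, where $x$ and $t$ consist of $n$ variables each. Suppose that the quadratic part of $\Phi(x,t,0)$ has the form $\sum t_ix_i+q(t)$. Then there is a coordinate system $(u,v,y)$ such that
$$
 \Phi=F(y)+\textstyle\sum u_iv_i\qquad\text{and}\qquad u_i\equiv x_i \mod (t,y)+\m^2\ .
$$
\end{lemma}

\section{Defects and their centers}\label{sec:center}

This section contains the main argument. We show that a factorization whose even endomorphisms come from one set of variables is supported on a graph over those variables. From now on, $S=k[[x_1,\dots,x_n]]$ and $T=k[[y_1,\dots,y_m]]$.

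\subsection{The cospan of a defect}

A {\em potential} is an element $W\in\m^2\subset S$ such that $Z(W)=S/J_W$ is finite-dimensional. The partial derivatives of $W$ then form a regular sequence. A {\em defect} from $W\in S$ to $V\in T$ is an object $P$ of $\MF(k[[x,y]],V-W)$. Defects are composed by completed tensor product over the intermediate variables, and form a bicategory \cite{cm,dm}. We write $\Pic(W)$ for the group of isomorphism classes of invertible defects from $W$ to itself.

Set $Z(P)=H^*\End(P)$, a $\ZZ/2$-graded algebra. By (F4), multiplication by $S$ and by $T$ gives a cospan
\begin{equation}\label{eq:cospan}
 Z(W)\longrightarrow Z(P)\longleftarrow Z(V)\ ,
\end{equation}
whose arrows have central images. This is the cospan \eqref{eq:intro-cospan} in the present setting.

An isomorphism $\varphi:S\to T$ with $\varphi(W)=V$ defines the {\em graph defect} $I_\varphi=\pi_*T$, where $\pi(x_i)=\varphi(x_i)$. The unit defect is $I_W=I_{\id}$, and $I_{\varphi'}\circ I_\varphi\cong I_{\varphi'\varphi}$. By Lemma~\ref{lem:end}, $Z(I_W)=Z(W)$, concentrated in even degree.

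\subsection{Deformation of a factorization}

\begin{prop}\label{prop:graph}
Let $A=T[[x]]$, and let $f\in\m^2\subset A$ satisfy $f(x,0)\in(x)^3$. Let $P\in\MF(A,f)$ be a non-zero object such that $T\to H^0\End(P)$ is surjective. Then $P\cong\pi_*M$ for a $T$-algebra homomorphism $\pi:A\to T$ and a minimal factorization $M$ of $\pi(f)$ over $T$.
\end{prop}

\begin{proof}
Take $P$ free, with differential $D$, and introduce variables $t_1,\dots,t_n$. We construct an odd element $D_t\in\End_A(P)[[t]]$ with $D_t|_{t=0}=D$, and an element $g\in(t)\,T[[t]]$, such that
\begin{equation}\label{eq:deform}
 D_t^2=\Phi\ ,\qquad \Phi:=f+\textstyle\sum t_ix_i-g\ .
\end{equation}
The choice $D_t=D$, $g=0$ solves this modulo $(t)$. Suppose that it is solved modulo $(t)^j$, and write
$$
 D_t^2-\Phi\equiv\sum_{|\alpha|=j}e_\alpha t^\alpha \mod (t)^{j+1}\ .
$$
The left side commutes with $D_t$, so each $e_\alpha$ is a closed even endomorphism of $P$. By hypothesis, $e_\alpha=-g_\alpha+Dh_\alpha+h_\alpha D$ with $g_\alpha\in T$ and $h_\alpha$ odd. Replacing $D_t$ by $D_t-\sum h_\alpha t^\alpha$ and $g$ by $g+\sum g_\alpha t^\alpha$ solves \eqref{eq:deform} modulo $(t)^{j+1}$. In the limit we obtain a solution.

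The first step shows that the coefficient $g_i\in T$ of $t_i$ in $g$ is homotopic to $x_i$ on $P$. Since $P\neq0$, the element $x_i-g_i$ is not a unit, so $g_i\in\m$. Hence $\Phi\in\m^2$, and the quadratic part of $\Phi(x,t,0)$ has the form $\sum t_ix_i+q(t)$. Lemma~\ref{lem:split} gives $\Phi=F(y)+\sum u_iv_i$. Lemma~\ref{lem:knorrer} then gives a homotopy equivalence of free factorizations
$$
 (P[[t]],D_t)\ \simeq\ M\otimes_TK(u;v)\ ,
$$
where $M$ is a factorization of $F$ over $T$, which we may take to be minimal.

Setting $t=0$ yields $P\simeq M\otimes_TK(\bar u;\bar v)$. Since $\bar u_i\equiv x_i$ modulo $(y)+\m^2$, the pair $(\bar u,y)$ is a coordinate system of $A$. Let $\pi$ be the projection $A\to A/(\bar u)=T$. Then $\pi(f)=F$, and $P\cong\pi_*M$ by (F2).
\end{proof}

\subsection{Factorizations with two surjective arrows}

We now apply this to a pair $W\in\m^2\subset S$, $V\in\m^2\subset T$.

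\begin{ass}\label{ass}
Either $W$ and $V$ both lie in $\m^3$, or $\mathrm{char}\,k\neq2$ and $n=m$.
\end{ass}

For use in Section~\ref{sec:sing} we treat two cases together:
\begin{itemize}
\item[(a)] $A=k[[x,y]]$ and $\lambda=1$, with $\mathfrak a_W=J_W$ and $\mathfrak a_V=J_V$;
\item[(b)] $A=k[[x,y,s]]$ and $\lambda=\lambda_0+s$ for some $\lambda_0\in k^\times$, with $\mathfrak a_W=(W)+J_W$ and $\mathfrak a_V=(V)+J_V$.
\end{itemize}

\begin{prop}\label{prop:two}
Suppose that Assumption~\ref{ass} holds. Let $P\in\MF(A,V-\lambda W)$ be such that multiplication induces isomorphisms
$$
 S/\mathfrak a_W\ \cong\ H^0\End(P)\ \cong\ T/\mathfrak a_V\ .
$$
Then $P\cong\pi_*M$, where $\pi:A\to T$ is a $T$-algebra homomorphism whose restriction $\psi:S\to T$ is an isomorphism, and $M$ is a minimal factorization of $V-\pi(\lambda)\psi(W)$ over $T$.
\end{prop}

\begin{proof}
Suppose first that $W,V\in\m^3$. Then $\mathfrak a_W$ and $\mathfrak a_V$ lie in $\m^2$, so $n=m$ is the embedding dimension of $H^0\End(P)$. Apply Proposition~\ref{prop:graph}, in case (b) with $s$ counted among the variables $x$. We obtain $P\cong\pi_*M$. An element $a\in S$ acts on $\pi_*M$ as $\psi(a)$. Therefore the composite of $\psi$ with $T\to T/\mathfrak a_V$ is surjective. It follows that $\psi$ is surjective on $\m/\m^2$, hence an isomorphism.

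Now let $\mathrm{char}\,k\neq2$ and $n=m$. The coranks of the Hessians of $W$ and $V$ both equal the embedding dimension of $H^0\End(P)$. By the usual splitting lemma there are coordinates in which
$$
 W=W_0(x')+\sum_{i=1}^lz_i^2\ ,\qquad V=V_0(y')+\sum_{i=1}^lw_i^2\ ,
$$
with the same $l$ and with $W_0,V_0\in\m^3$. Choose a square root $\mu$ of $\lambda$. Then
$$
 V-\lambda W=V_0-\lambda W_0+\textstyle\sum(w_i-\mu z_i)(w_i+\mu z_i)\ .
$$
By Lemma~\ref{lem:knorrer}, $P\cong P_0\otimes K(w-\mu z;w+\mu z)$ for a factorization $P_0$ of $V_0-\lambda W_0$ with the same endomorphism algebra. Since $z_i\in J_W$ and $w_i\in J_V$, the first case applies to $P_0$ and gives $P_0\cong\pi_{0*}M_0$. Extend $\pi_0$ to $\pi$ by $z_i\mapsto\pi_0(\mu)^{-1}w_i$, and let $M$ be the extension of scalars of $M_0$ to $T$. Then $P\cong\pi_*M$ by (F2), and $\psi$ is an isomorphism.
\end{proof}

\section{Automorphisms of centers}\label{sec:auto}

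In this section $W$ and $V$ are potentials. We first classify the invertible defects, and then express the answer in terms of the bulk.

\subsection{Invertible defects}

\begin{thm}\label{thm:invertible}
Suppose that Assumption~\ref{ass} holds. For a defect $P$ from $W$ to $V$, the following are equivalent.
\begin{itemize}
\item[(i)] $P$ is invertible.
\item[(ii)] Both arrows of the cospan \eqref{eq:cospan} are isomorphisms.
\item[(iii)] $P\cong I_\varphi$ or $P\cong I_\varphi[1]$ for an isomorphism $\varphi:S\to T$ with $\varphi(W)=V$.
\end{itemize}
\end{thm}

\begin{proof}
It is clear that (iii) implies (i). If $P$ is invertible, then $P\circ(-)$ is an equivalence which is linear over the source variables and sends $I_W$ to $P$. So $Z(W)=Z(I_W)\to Z(P)$ is an isomorphism. The same argument applies to $V$. Thus (i) implies (ii).

Assume (ii). By case (a) of Proposition~\ref{prop:two}, $P\cong\pi_*M$ with $M$ minimal and $\psi$ an isomorphism. Put $a_i=\psi(\partial_iW)$. This is a regular sequence in $T$. Let $C$ be the cone of the unit map $T\to\End_T(M)$. By Lemma~\ref{lem:end}, tensoring the unit map with $K(a;0)$ gives on cohomology the map
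$$
 T/(a)\longrightarrow Z(P)\ ,\qquad 1\longmapsto\id\ .
$$
Under $\psi$ this is the left arrow of \eqref{eq:cospan}. Hence $C\otimes K(a;0)$ is acyclic.

Let $N$ be a $\ZZ/2$-graded complex of finitely generated $T$-modules and let $b\in\m$. If $N\otimes K(b;0)$ is acyclic, then $b$ acts bijectively on $H^*(N)$, so $N$ is acyclic by Nakayama's lemma. Applying this $n$ times shows that $C$ is acyclic. Then $C\otimes K(y;0)$ is acyclic as well, and so is $C/\m C$. In other words, $k\to\End_k(M/\m M)$ is a quasi-isomorphism. The differential of the target is zero because $M$ is minimal. Therefore $M$ has rank one.

Thus $M$ is $T$ or $T[1]$ with $D=0$. In particular $V-\psi(W)=D^2=0$, and (iii) holds with $\varphi=\psi$.
\end{proof}

\begin{rema}
Let $\mathrm{char}\,k\neq2$ and let $n$, $m$ be arbitrary. If $n-m$ is even, Kn\"orrer periodicity reduces the classification to the case $n=m$. If $n-m$ is odd, there are no invertible defects. Indeed, the left and right adjoints of $P$ are the dual factorization shifted by $n$ and by $m$, in some order \cite{cm}. For invertible $P$ they are isomorphic, which would give an odd unit in $Z(P)\cong Z(W)$.
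\end{rema}

\subsection{The Picard groupoid in terms of the bulk}

For the rest of this section let $W,V\in\m^3$. Every algebra isomorphism $\alpha:Z(W)\to Z(V)$ lifts to a homomorphism $\varphi:S\to T$. Since the Jacobian ideals lie in $\m^2$, the lift is an isomorphism, and $\varphi(J_W)=J_V$. By Taylor's formula, the class of $\varphi(W)$ modulo $J_V^2$ does not depend on the lift.

\begin{defn}
The isomorphism $\alpha$ is {\em admissible} if $\varphi(W)\equiv V$ modulo $J_V^2$. We denote the group of admissible automorphisms of $Z(W)$ by $G(W)$.
\end{defn}

The next lemma is an instance of Tougeron's implicit function argument.

\begin{lemma}\label{lem:lift}
An admissible isomorphism has a lift $\varphi$ with $\varphi(W)=V$.
\end{lemma}

\begin{proof}
Identify $S$ with $T$ by any lift. Then $J_W=J_V$, and $V-W=p^{\mathsf T}Cp$ for some matrix $C$, where $p$ is the column vector of the $\partial_iW$. Since $W\in\m^3$, we have
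$$
 W(x+h)=W(x)+h^{\mathsf T}p+h^{\mathsf T}q(x,h)\,h
$$
for a matrix $q$ with entries in the ideal $(x,h)$. Put $h=Bp$. Then $W(x+h)=V(x)$ provided that
$$B^{\mathsf T}=C-B^{\mathsf T}q(x,Bp)\,B\ .$$
The right side is an $\m$-adic contraction in $B$, so there is a solution. The substitution $x\mapsto x+h$ is the identity modulo $J_W$.
\end{proof}

\begin{lemma}\label{lem:trivial}
Let $\varphi$ be an automorphism of $S$ which fixes $W$ and induces the identity on $Z(W)$. Then $I_\varphi\cong I_W$.
\end{lemma}

\begin{proof}
The defect $I_\varphi$ is supported on $x=y+h(y)$, where $h_i\in J:=J_W\subset k[[y]]$. Put $u=x-y$ and write $W(y)-W(x)=\sum u_iv_i$ with $v_i\in\m^2$. Then $I_W\cong K(u;v)$ and $v_i(y,y)=-\partial_iW(y)$.

The elements $\bar v_i=v_i(y+h,y)$ are congruent to $-\partial_iW$ modulo $\m J$. Hence they generate $J$ and form a regular sequence. Moreover, $\sum h_i\bar v_i=W(y)-W(y+h)=0$. So $h=B\bar v$ for an alternating matrix $B$ over $k[[y]]$.

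Put $u'=u-Bv$. Then $\sum u_i'v_i=\sum u_iv_i$. The $u_i'$ vanish on $x=y+h$ and are congruent to the $u_i$ modulo $\m^2$, so they generate the ideal of this graph. By (F2), $I_\varphi\cong K(u';v)$. Finally, conjugation by
$$
 \prod_{i<j}\Big(1-B_{ij}\,\frac{\partial}{\partial\theta_i}\frac{\partial}{\partial\theta_j}\Big)
$$
carries the differential of $K(u;v)$ to that of $K(u';v)$.
\end{proof}

An invertible defect $P$ determines an isomorphism $\alpha_P:Z(W)\to Z(V)$, namely the left arrow of \eqref{eq:cospan} followed by the inverse of the right one. For $I_\varphi$ and $I_\varphi[1]$, this is the isomorphism induced by $\varphi$.

\begin{thm}\label{thm:bulk}
Let $W,V\in\m^3$ be potentials.
\\[.3em]
(i) The map $P\mapsto\alpha_P$ is a bijection from invertible defects, up to isomorphism and shift, to admissible isomorphisms $Z(W)\to Z(V)$.
\\[.3em]
(ii) $\Pic(W)\cong G(W)\times\ZZ/2$, and this group is finite.
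\\[.3em]
(iii) If $\mathrm{char}\,k=0$, then $G(W)$ acts faithfully on $\m/\m^2$. If in addition $W$ is homogeneous, then $G(W)$ is the group of linear substitutions fixing $W$.
\end{thm}

\begin{proof}
(i) By Theorem~\ref{thm:invertible}, $\alpha_P$ is admissible. The map is surjective by Lemma~\ref{lem:lift}. It is injective by Theorem~\ref{thm:invertible} and Lemma~\ref{lem:trivial}.

(ii) By (i) and Lemma~\ref{lem:trivial}, the graph defects form a subgroup isomorphic to $G(W)$. The defect $I_W[1]$ is central. It is not isomorphic to $I_W$, because $Z(I_W)$ has no odd part. This gives the product decomposition.

Admissibility makes sense for automorphisms of $Z(W)\otimes B$ over any commutative $k$-algebra $B$. It defines a closed subgroup scheme of the affine algebraic group scheme $\Aut\,Z(W)$. A tangent vector at the identity is a derivation $\sum\xi_i\partial_i$ with $\sum\xi_i\,\partial_iW\in J_W^2$. The $Z(W)$-module $J_W/J_W^2$ is free on the $\partial_iW$, so all $\xi_i$ lie in $J_W$ and the derivation is zero. Hence the group scheme is finite.

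(iii) An automorphism of $Z(W)$ acting trivially on $\m/\m^2$ is unipotent. In characteristic zero, a unipotent element of finite order is trivial. If $W$ is homogeneous and $\varphi(W)=W$, then the linear part of $\varphi$ also fixes $W$.
\end{proof}

Over $\mathbb C$, the finiteness of the symmetry group of a singularity is classical, see \cite[Sect.\,13.2]{he}. The content of part (ii) is that this group accounts for all invertible defects.

\section{Singularity categories}\label{sec:sing}

Defects correspond to functors which respect the $2$-periodic structure. The singularity category is a $\ZZ$-graded dg category, and its equivalences need not respect this structure. In this section we show that the difference amounts to one extra variable, which is case (b) of Proposition~\ref{prop:two}.

Let $n,m\geq1$. We assume that $R=S/(W)$ and $R'=T/(V)$ are isolated singularities. This means that $W,V\in\m^2$ and that the Tyurina algebras $\tau(W)=S/((W)+J_W)$ and $\tau(V)$ are finite-dimensional.

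Let $\beta$ be a variable of degree $2$. Define $\Sg(W)$ to be the dg category over $k$ of finitely generated graded free $S[\beta^{\pm1}]$-modules with an endomorphism $D$ of degree one such that $D^2=\beta W$. Its objects are the free factorizations of $W$, and its morphism complexes are the $2$-periodic unfoldings of the previous ones. It is the standard dg model of $D^b(R)/\mathrm{Perf}(R)$ \cite{eis,buch}. We use $\beta'$ for the corresponding variable of $\Sg(V)$. By a {\em dg equivalence} we mean an invertible dg bimodule over $k$. Every quasi-equivalence gives one.

An isomorphism $R\to R'$ with $n=m$ lifts to an isomorphism $\psi:S\to T$ such that $V=g\,\psi(W)$ for a unit $g$. Base change along $\psi$ and $\beta\mapsto g\beta'$ is a dg equivalence $\Sg(W)\to\Sg(V)$, which models extension of scalars from $R$ to $R'$. We call it {\em geometric}.

\subsection{Kernels}

Put $\Omega=k[\lambda^{\pm1}][[x,y]]$, and let $\mathcal K$ be the dg category of free factorizations of $V-\lambda W$ over $\Omega$, unfolded with the variable $\beta'$. Setting $\beta=\lambda\beta'$ gives a dg functor
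$$
 \Sg(W)^{\mathrm{op}}\otimes_k\Sg(V)\longrightarrow\mathcal K\ ,\qquad (N,N')\longmapsto N^\vee\boxtimes N'\ .
$$
Every $P\in\mathcal K$ thus defines a bimodule $X_P(N,N')=\Hom(N^\vee\boxtimes N',P)$.

\begin{lemma}\label{lem:kernel}
(i) The functor $\boxtimes$ is quasi-fully faithful.
\\[.3em]
(ii) Let $V=W$, and let $\Delta\in\mathcal K$ represent $\Omega/(x-y,\lambda-1)$. Then $X_\Delta$ is the diagonal bimodule. It is perfect, and multiplication by $S$ identifies its endomorphism algebra in degree zero with $\tau(W)$.
\end{lemma}

\begin{proof}
(i) On morphism complexes, $\boxtimes$ is base change along
$$B:=S[\beta^{\pm1}]\otimes_kT[\beta'^{\pm1}]\longrightarrow\Omega[\beta'^{\pm1}]\ ,$$
applied to a complex $C$ which is free of finite rank over $B$. By (F4), the elements $x_i^l,y_j^l$ are null-homotopic on $C$ for large $l$. So $C$ is a $B$-linear homotopy summand of $C\otimes K(x^l,y^l;0)$, and it suffices to treat this complex. The sequence $(x^l,y^l)$ is regular in both rings, and the two quotient rings coincide. Hence both sides are quasi-isomorphic to $C/(x^l,y^l)C$.

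(ii) By (F1), $X_\Delta(N,N')\simeq\Hom(N',N)$, naturally in $N$ and $N'$. As in Lemma~\ref{lem:end}, $\End(\Delta)$ is computed by the Koszul complex over $S$ of the $n+1$ elements $\partial_1W,\dots,\partial_nW,W$. They generate an ideal of depth $n$, so the Koszul homology vanishes in degrees $\geq2$. The even part is therefore $\tau(W)$.

It remains to show that $\Delta$ lies in the thick subcategory generated by the objects $N^\vee\boxtimes N'$, for on that subcategory $P\mapsto X_P$ is fully faithful by (i) and takes perfect values. The subcategory contains $\Omega/(x,y)=k[\lambda^{\pm1}]$, which up to shift is obtained from the residue fields of $S$ and $T$.

The elements $x_i^l,y_j^l$ are null-homotopic on $\Delta$ for large $l$. By (F4) and (F2), $\Delta$ is a summand of $\Delta/(x^l,y^l)\Delta$. The latter has a finite filtration by powers of $(x,y)$, whose quotients are complexes of finitely generated free $k[\lambda^{\pm1}]$-modules. Each such complex is an extension of its boundaries, shifted, by its cycles. Both are free over the principal ideal domain $k[\lambda^{\pm1}]$ and have zero differential. The claim follows from (F1).
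\end{proof}

\begin{lemma}\label{lem:complete}
Let $X$ be a dg equivalence from $\Sg(W)$ to $\Sg(V)$. Then there are $\lambda_0\in k^\times$ and a free factorization $P$ of $V-(\lambda_0+s)W$ over $A=k[[x,y,s]]$ such that
$$X(N,N')\simeq\Hom_A\big((N^\vee\boxtimes N')\otimes_\Omega A,\,P\big)$$
as bimodules, and such that multiplication induces isomorphisms $\tau(W)\cong H^0\End(P)\cong\tau(V)$.
\end{lemma}

\begin{proof}
Tensoring with $X$ on either side is an equivalence of derived categories of bimodules which sends the diagonal to $X$. By Lemma~\ref{lem:kernel}\,(ii), $X$ is perfect, and multiplication by $S$ and by $T$ gives $\tau(W)\cong H^0\End(X)\cong\tau(V)$. By Lemma~\ref{lem:kernel}\,(i), $X$ is the summand of some $X_Q$ cut out by an idempotent $e\in H^0\End(Q)$, and $H^0\End(X)=e\,H^0\End(Q)\,e$.

This algebra is local and finite-dimensional. The unit $\lambda\in\Omega$ therefore acts on it as $\lambda_0$ plus a nilpotent element, with $\lambda_0\neq0$. So $e$ is annihilated by a power of the maximal ideal $\mathfrak n=(x,y,\lambda-\lambda_0)$. Let $A$ be the completion of $\Omega$ at $\mathfrak n$. By (F3), $e$ cuts out a summand $P$ of $Q\otimes_\Omega A$.

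Since $A$ is flat over $\Omega$, the cohomology of morphism complexes commutes with completion. The groups $H^jX(N,N')$ and $H^0\End(X)$ are finitely generated $\Omega$-modules annihilated by a power of $\mathfrak n$, so completion does not change them. This proves both claims.
\end{proof}

\subsection{Equivalences are geometric}

\begin{thm}\label{thm:sing}
Let $R=S/(W)$ and $R'=T/(V)$ be isolated hypersurface singularities satisfying Assumption~\ref{ass}. Every dg equivalence $\Sg(W)\to\Sg(V)$ is isomorphic to a geometric one or to the shift of a geometric one. In particular, if such an equivalence exists, then $R\cong R'$.
\end{thm}

\begin{proof}
Take $P$ as in Lemma~\ref{lem:complete}. By case (b) of Proposition~\ref{prop:two}, $P\cong\pi_*M$, where $\psi=\pi|_S$ is an isomorphism and $M$ is a minimal factorization of $V-g\,\psi(W)$ with $g=\pi(\lambda)$. In particular $n=m$. As $P$ is free, the isomorphism is represented by a closed map $P\to\pi_*M$. It induces a quasi-isomorphism of bimodules
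$$
 X(N,N')\ \simeq\ \Hom_T\big(N',\,M\otimes_T\psi^*N\big)\ ,
$$
where $\psi^*$ denotes base change along $\psi$ and $\beta\mapsto g\beta'$. Thus the equivalence is the functor $N\mapsto M\otimes_T\psi^*N$.

Let $r$ be the rank of $M$, and regard the residue field $k$ as a factorization of $W$. Its image is $M/\m M$, a direct sum of $r$ copies of $k$ or $k[1]$. The object $k$ is represented by a Koszul factorization $K(x;v)$ with $v_i\in\m$. By (F1), the even and odd endomorphisms of $k$ together have dimension $2^n$, and the same holds for $V$. Since the functor is fully faithful, $2^n=r^2\,2^n$.

So $r=1$. Hence $M$ is $T$ or $T[1]$ with $D=0$, and $V=g\,\psi(W)$.
\end{proof}

\section{Projective hypersurfaces}\label{sec:graded}

In this section $\mathrm{char}\,k=0$, and $W\in k[x]$ and $V\in k[y]$ are homogeneous polynomials of degree $d\geq3$ with isolated critical points. Let $\Gr(W)$ be the dg category of $\ZZ$-graded free factorizations of $W$ over $k[x]$. Its degree shift $(1)$ satisfies $(d)=[2]$. A linear isomorphism $\varphi$ with $\varphi(W)=V$ induces an equivalence $\varphi^*:\Gr(W)\to\Gr(V)$.

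\subsection{Graded kernels}

Let $L=\ZZ^2/\ZZ(d,-d)$, and give $x_i$ the degree $(1,0)$ and $y_j$ the degree $(0,1)$. The element $\chi=(1,-1)$ has order $d$, and $L/\ZZ\chi=\ZZ$. Coarsening the grading is a functor $\Res$ from $L$-graded to $\ZZ$-graded factorizations of $V-W$. It has a two-sided adjoint $\Ind$, and
$$
 \Ind\,\Res\,E\cong\bigoplus_{j\in\ZZ/d}E(j\chi)\ ,\qquad
 \Res\,\Ind\,P\cong\bigoplus_{\zeta^d=1}P_\zeta\ ,
$$
where $P_\zeta$ is the pull-back of $P$ along $y\mapsto\zeta y$. Both homotopy categories have finite-dimensional morphism spaces and are Krull--Schmidt.

We use the following theorem of Ballard, Favero and Katzarkov \cite[Sect.\,5]{bfk}. The homotopy category of dg functors $\Gr(W)\to\Gr(V)$ is equivalent to that of $L$-graded free factorizations of $V-W$. Under this equivalence, twisting by $\chi$ corresponds to conjugation by the degree shift, and $\Ind\,P$ corresponds to the functor $P\otimes_{k[x]}(-)$. In particular, $\Ind\,I_W$ corresponds to the identity.

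\begin{lemma}\label{lem:descend}
Let $\Phi:\Gr(W)\to\Gr(V)$ be a dg equivalence with $\Phi\circ(1)\cong(1)\circ\Phi$. Then $\Phi\cong P\otimes_{k[x]}(-)$ for a $\ZZ$-graded factorization $P$ of $V-W$.
\end{lemma}

\begin{proof}
The summands $(I_W)_\zeta$ of $\Res\,\Ind\,I_W$ are indecomposable, and they are pairwise non-isomorphic by Theorem~\ref{thm:bulk}. They are permuted transitively by the $d$-th roots of unity, whereas the restriction of any $L$-graded object is invariant. So $\Ind\,I_W$ is indecomposable. The kernel $E$ of $\Phi$ has the same endomorphism algebra, which is therefore local.

By hypothesis $E(\chi)\cong E$. Hence $\End(\Res\,E)=\bigoplus_j\Hom(E,E(j\chi))$ is a crossed product of $\End(E)$ with $\ZZ/d$. The radical of $\End(E)$ generates a nilpotent ideal in it. The quotient is a twisted group algebra of $\ZZ/d$, and so is isomorphic to $k^d$. Lifting idempotents gives $\Res\,E=P_1\oplus\dots\oplus P_d$ with all $P_i\neq0$. Applying $\Ind$ yields $\bigoplus_i\Ind\,P_i\cong E^{\oplus d}$. By the Krull--Schmidt property, $\Ind\,P_1\cong E$.
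\end{proof}

\subsection{Equivalences of Kuznetsov components}

Let $X\subset\PP^{n-1}$ be the hypersurface $W=0$. Its stabilizer $\Lin(X)\subset\mathrm{PGL}_n$ is the quotient of $G(W)$ by the scalar matrices $\zeta$ with $\zeta^d=1$.

\begin{thm}\label{thm:graded}
Every dg equivalence $\Phi:\Gr(W)\to\Gr(V)$ with $\Phi\circ(1)\cong(1)\circ\Phi$ is isomorphic to $\varphi^*\circ(j)[\epsilon]$ for a linear isomorphism $\varphi$ with $\varphi(W)=V$, an integer $j$, and $\epsilon\in\{0,1\}$. The centralizer of $(1)$ in the group of dg autoequivalences of $\Gr(W)$ is
$$\Lin(X)\times\ZZ^2/\ZZ(d,-2)\ ,$$
where the second factor is generated by $(1)$ and $[1]$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:descend}, $\Phi$ and its inverse are given by $\ZZ$-graded factorizations $P$ and $Q$. The composite $Q\circ P$ is homotopy equivalent to a graded free factorization of finite rank \cite{dm}, and $\Ind(Q\circ P)\cong\Ind\,I_W$. Applying $\Res$ and the Krull--Schmidt property gives $Q\circ P\cong(I_W)_\zeta$ for some $\zeta$. Likewise $P\circ Q\cong(I_V)_{\zeta'}$. So $P$ is an invertible graded defect.

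As in the proof of Theorem~\ref{thm:invertible}, summing over all degree shifts, both arrows $Z(W)\to Z(P)\leftarrow Z(V)$ are isomorphisms. These algebras are graded and finite-dimensional, so they are unchanged by completion. By Theorem~\ref{thm:invertible}, the completion of $P$ is isomorphic to $I_\varphi[\epsilon]$. The linear part of $\varphi$ also carries $W$ to $V$. By Theorem~\ref{thm:bulk}, we may replace $\varphi$ by its linear part.

The space of ungraded morphisms $I_\varphi[\epsilon]\to P$ is the finite direct sum of its homogeneous components, and $Z(P)$ is local. Hence some homogeneous component of an isomorphism is again an isomorphism. This gives $P\cong I_\varphi(j)[\epsilon]$ and proves the first statement.

For $V=W$, the functor $\varphi^*\circ(j)[\epsilon]$ is the identity if and only if $I_\varphi(j)[\epsilon]\cong(I_W)_\zeta$ for some $\zeta$. By Theorem~\ref{thm:bulk}, this forces $\varphi$ to be a scalar and $\epsilon=0$. It also forces $j=0$, since the homogeneous units of $Z(W)$ have degree zero. The second statement follows.
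\end{proof}

For $d\leq n$, Orlov's theorem \cite{orlov} identifies $\Gr(W)$ with the dg category
$$
 \Ku(X)=\langle\mathcal O_X,\dots,\mathcal O_X(n-d-1)\rangle^\perp\ \subset\ D^b(X)\ .
$$
The dg equivalences between such categories are the equivalences of Fourier--Mukai type.

\begin{cor}\label{cor:ku}
Let $X,X'\subset\PP^{n-1}$ be smooth hypersurfaces of degree $d$, where $3\leq d<n$ and $\gcd(d,n)=1$. Every Fourier--Mukai equivalence $\Ku(X)\to\Ku(X')$ is the composite of a shift, a power of $(1)$, and the equivalence induced by a projective isomorphism between $X$ and $X'$. The group of Fourier--Mukai autoequivalences of $\Ku(X)$ is $\Lin(X)\times\ZZ^2/\ZZ(d,-2)$.
\end{cor}

\begin{proof}
The Serre functor of $\Gr(W)$ is $(-n)[n]$, see \cite{fk}. A dg equivalence commutes with Serre functors and with $[1]$. It therefore commutes with $(n)$ and with $(d)=[2]$, and hence with $(1)$. Now apply Theorem~\ref{thm:graded}.
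\end{proof}

\begin{rema}
(i) For a cubic threefold the group is $\Aut(X)\times\ZZ$, as expected from \cite{flz}.
\\[.3em]
(ii) For $d=n$ we have $\Ku(X)=D^b(X)$. In this case Theorem~\ref{thm:graded} computes the centralizer of the autoequivalence $(1)$ of a Calabi--Yau hypersurface. When $\gcd(d,n)>1$, we do not determine the equivalences which fail to commute with $(1)$.
\end{rema}

\appendix

\section{Appendix}\label{app}

\subsection{Proof of Lemma~\ref{lem:knorrer}}

By induction we may take $n=1$. Put $K=K(u;v)$. By (F1) and (F2), morphisms $M\otimes K\to M'\otimes K$ are computed by
$$
 \Hom_T(M,M')\otimes_T\big(T[[v]]\xrightarrow{\ v\ }T[[v]]\big)\ .
$$
The second factor is $T$-linearly homotopy equivalent to $T$, so the functor is fully faithful.

Let $P$ be a free factorization of $F+uv$, and put $N=P/(u,v)P$. This is a free factorization of $F$ over $T$. The elements $u$ and $v$ are partial derivatives of $F+uv$. By (F4) and (F2), $P$ is a summand of $P\otimes K(u,v;0,0)\cong N$. Since $v$ is null-homotopic on $K$, we also have
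$$
 N\ \cong\ N\otimes_TK(u,v;v,0)\ =\ N\otimes_TK\otimes K(v;0)\ \cong\ (N\oplus N[1])\otimes_TK\ .
$$
Thus $P$ is a summand of an object in the image. By (F3) and full faithfulness, $P$ itself lies in the image. \qed

\subsection{Proof of Lemma~\ref{lem:split}}

Let $\Phi_2$ be the quadratic part of $\Phi$, and put $v_i=\partial\Phi_2/\partial x_i$. Then $v_i$ is the sum of $t_i$ and a linear form in $y$. On the subspace $v=0$, the form $\Phi_2$ depends only on $y$. So $\Phi_2=F(y)+\sum u_iv_i$ for some linear forms $u_i$. Differentiating with respect to $x$ gives $u_i\equiv x_i$ modulo $(t,y)$. In particular, $(u,v,y)$ is a coordinate system.

Suppose that $\Phi=F(y)+\sum u_iv_i+\rho$ with $\rho\in\m^j$ and $j\geq3$. Write
$$\rho=c(y)+\textstyle\sum u_ia_i+\sum v_ib_i\qquad\text{with}\quad a_i,b_i\in\m^{j-1},\quad c\in\m^j\ .$$
Replace $u_i$, $v_i$ and $F$ by $u_i+b_i$, $v_i+a_i$ and $F+c$. The new remainder is $-\sum a_ib_i\in\m^{j+1}$. These substitutions converge and do not change $u$ and $v$ modulo $\m^2$. \qed

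\end{document}
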